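\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\I}{\mathbf 1}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sX}{\mathcal X}
\newcommand{\Mhom}{\mathcal M_{\mathrm{hom}}}
\newcommand{\Kb}{\mathrm K^{\mathrm b}}
\newcommand{\FD}{\mathrm{FD}}
\newcommand{\iso}{\xrightarrow{\sim}}

\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\textnormal{\theenumi}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
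\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Finite-dimensional motives and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that if Chow motives are finite-dimensional in the sense of Kimura and
O'Sullivan, then Grothendieck's standard conjectures of Lefschetz and K\"unneth type
hold, in any characteristic.
In characteristic $0$ finite-dimensionality thus implies all the standard conjectures,
so that homological motives form a super Tannakian category, and it implies the
conservativity conjecture.
The algebraic cycles required are produced by degenerating double covers.
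\end{abstract}

\maketitle

\section{Introduction}

The category $\Mhom(k)$ of motives modulo homological equivalence over a field $k$ is
the basic example of a pseudo-Tannakian category in the sense of O'Sullivan
\cite{OS20}, and it therefore has a super Tannakian hull.
Grothendieck's standard conjectures predict that nothing is added by passing to the
hull, because $\Mhom(k)$ should already be semisimple abelian.
In characteristic $0$ what is missing is a supply of algebraic cycles, namely those
inverting the hard Lefschetz isomorphisms.
Our purpose is to obtain these cycles from a conjecture which appears to be of a
quite different kind.

A Chow motive is called \emph{finite-dimensional} if it is the direct sum of a motive
with a vanishing exterior power and a motive with a vanishing symmetric power.
Kimura \cite{Kim05} and O'Sullivan (see \cite[\S 9]{AK02}) conjectured that every Chow
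motive is finite-dimensional.
This amounts to two statements.
The first is the \emph{sign conjecture}, that the projection onto the even part of the
cohomology of a smooth projective variety is algebraic.
The second is that there are no \emph{phantoms}, i.e.\ no non-zero Chow motives with
zero cohomology.
As far as we know the sign conjecture is the only part of the standard conjectures
which has been deduced from finite-dimensionality, and in applications the two
hypotheses are commonly assumed side by side.

Our main result (Theorem~\ref{t:main}) is the following.
\emph{If all smooth projective varieties of dimension at most $n$ in a given
characteristic have finite-dimensional Chow motives, then they all satisfy the standard
conjectures of Lefschetz and K\"unneth type.}
The hypothesis need only be imposed over one algebraically closed field of infinite
transcendence degree.
The Kimura--O'Sullivan conjecture over $\bC$ thus implies, for every field $k$ of
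characteristic $0$, that homological and numerical equivalence coincide and that
$\Mhom(k)$ is its own super Tannakian hull.
By work of Abdulali and Andr\'e it also implies the variational Hodge conjecture and
the Hodge conjecture for all abelian varieties (Corollary~\ref{c:char0}).
It is equivalent to the sign conjecture together with the conservativity of the
realisation functor on Voevodsky's geometric motives (Corollary~\ref{c:cons}).
Over finite fields the sign conjecture is known, and the Lefschetz standard conjecture
there follows from the absence of phantoms in characteristic $p$ alone
(Theorem~\ref{t:finite}).

Voevodsky's conjecture \cite{Voe95} that numerically trivial cycles are smash nilpotent
implies finite-dimensionality.
We prove part of the converse.
In any characteristic, finite-dimensionality implies Voevodsky's conjecture for
$1$-cycles, and hence for threefolds (Corollary~\ref{c:onecycles}), and it implies that
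every cycle on a motive of negative weight is smash nilpotent
(Corollary~\ref{c:negative}).

These results are implications between conjectures.
Neither finite-dimensionality nor the standard conjectures are proved here, and in
positive characteristic we do not obtain the equality of homological and numerical
equivalence for all cycles.
The closest earlier result is Beilinson's theorem \cite{Bei12} that in characteristic
$0$ the standard conjectures follow from the existence of a motivic $t$-structure, a
hypothesis which implies finite-dimensionality.
Bondarko \cite{Bon18} showed that conservativity implies finite-dimensionality of
numerical motives.
For the implications previously known between these conjectures see
\cite{Ayo17} and \cite{Kah23}.

The cycles come from a statement about a single fibration (Theorem~\ref{t:split}).
Let $f:X \to \bP^1$ be a morphism from a smooth projective variety, with smooth fibre
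$i:Y \to X$ above $0$.
Pulling $f$ back to the conic $xy = t$ along $(x,y) \mapsto x+y$ gives a double cover
$X'$ of $X$ over $k((t))$, which degenerates to two copies of $X$ glued along $Y$.
Motivic nearby cycles followed by the weight complex functor send $h(X')$ to a complex
of Chow motives
\begin{equation}\label{e:intro}
h(Y)(-1) \longrightarrow h(X) \oplus h(X) \xrightarrow{(i^*,-i^*)} h(Y).
\end{equation}
Both functors preserve tensor products.
If all the motives involved are finite-dimensional, \eqref{e:intro} is therefore a
finite-dimensional object of the homotopy category of complexes.
This is very restrictive, because a shift interchanges even and odd objects.
After a contractible summand is removed, every differential must reverse parity, and
so vanishes on cohomology.
Hence there is an algebraic correspondence $s$ with $i^* s i^* = i^*$ on cohomology.
Informally, $s$ arises on the special fibre from the rational equivalences which make
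the powers of the even and odd parts of $h(X')$ vanish.
Applying this to Lefschetz pencils and using monodromy gives the inverses of the
Lefschetz isomorphisms.

Several of the ingredients come from elsewhere.
The idea of transporting the vanishing of Schur functors along motivic nearby cycles is
Ayoub's \cite[\S 5]{Ayo07a}, who used it to study Schur finiteness.
Weight complexes of finite-dimensional mixed motives were considered, modulo numerical
equivalence, in \cite{Bon18}, and the removal of contractible summands is closely related
to the minimal weight filtrations of Wildeshaus \cite{Wil18}.
The complex \eqref{e:intro} is a motivic form of the first page of the weight spectral
sequence of Steenbrink and Rapoport--Zink.
The link between the Lefschetz standard conjecture and algebraic classes on the fibres
of a family goes back to Abdulali \cite{Abd94} and Andr\'e \cite{And96,And06}.

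Section~\ref{s:prelim} collects the conventions and known facts.
Finite-dimensional complexes are analysed in Section~\ref{s:cx}, and in
Section~\ref{s:near} we compute \eqref{e:intro} and deduce the splitting of $i^*$.
Section~\ref{s:pencil} treats pencils of hyperplane sections.
The main results are proved in Section~\ref{s:std}, and the applications to smash
nilpotence in Section~\ref{s:smash}.

\section{Preliminaries}\label{s:prelim}

This section recalls what is needed about finite-dimensional objects, motives and the
standard conjectures.

Tensor categories are additive, $\Q$-linear and symmetric monoidal, and tensor functors
are $\Q$-linear and strong symmetric monoidal.
An object $M$ is \emph{even} (resp.\ \emph{odd}) if for some $N$ the antisymmetrising
(resp.\ symmetrising) idempotent of $\Q[\mathfrak S_N]$ acts as $0$ on $M^{\otimes N}$.
It is \emph{finite-dimensional} if it is the direct sum of an even and an odd object.
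Each of these properties is preserved by direct sums and by tensor functors.
A morphism $f$ is \emph{tensor nilpotent} if $f^{\otimes N} = 0$ for some $N$.
Such morphisms form a tensor ideal.

Let $\sA$ be a pseudo-abelian rigid tensor category with $\End(\I) = \Q$.
The morphisms $f$ with $\tr(gf) = 0$ for every $g$ in the opposite direction form the
largest proper tensor ideal $\sN$ of $\sA$.
We use the following results of Kimura, O'Sullivan, Andr\'e and Kahn
\cite{Kim05}, \cite[\S\S 9.1, 9.2]{AK02}.
\begin{itemize}
\item[(F1)] The finite-dimensional objects form a rigid tensor subcategory
$\sA_{\mathrm{fd}}$ of $\sA$ which is closed under direct summands.
\item[(F2)] Any morphism from an even to an odd object, or from an odd to an even
object, is tensor nilpotent.
\item[(F3)] If $M$ is finite-dimensional, the ideal $\sN(M,M)$ of $\End(M)$ is nilpotent.
\item[(F4)] The category $\sA_{\mathrm{fd}}/\sN$ is semisimple abelian, and its objects
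have finite length.
\end{itemize}

Varieties are of pure dimension, and Chow groups have rational coefficients.
For a field $k$ we write $\sM(k)$ for the category of Chow motives over $k$.
The motive $h(X)$ of a smooth projective variety is contravariant in $X$, and Tate
twists are normalised by
\begin{equation*}
\Hom(\I,h(X)(r)) = \CH^r(X).
\end{equation*}
Thus $h(\bP^1) = \I \oplus \I(-1)$.
Morphisms between twists of motives of varieties will be called correspondences, and
$r^t$ denotes the transpose of $r$.

Fix a prime $\ell$ invertible in $k$, and write $H^j(X)$ for
$H^j(X_{\overline k},\Q_\ell)$.
Twists will be omitted from the notation for the cohomology of varieties.
We have a tensor functor $H$ from $\sM(k)$ to graded vector spaces with the Koszul
symmetry, where $H(\I(-1))$ lies in degree $2$.
The pseudo-abelian hull of the quotient of $\sM(k)$ by the kernel of $H$ is $\Mhom(k)$.
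The facts above apply to both $\sM(k)$ and $\Mhom(k)$, with $\sN$ given by numerical
equivalence.
In $\Mhom(k)$ every tensor nilpotent morphism is $0$, and $h(X)$ is finite-dimensional
if and only if $X$ satisfies the sign conjecture.
By (F3), an endomorphism of a finite-dimensional Chow motive which induces the identity
on cohomology is invertible.
In particular such a motive is not a phantom.

The following lemma is well known.

\begin{lem}\label{l:field}
Let $k'$ be an extension of $k$.
A Chow motive $M$ over $k$ is finite-dimensional if and only if $M_{k'}$ is.
\end{lem}

\begin{proof}
Suppose that $M_{k'}$ is finite-dimensional.
We may assume that $k'$ contains $\overline k$.
The idempotent defining the decomposition of $M_{k'}$, and the finitely many rational
equivalences involved, spread out over a smooth $\overline k$-variety.
Restricting to a closed point shows that $M_{\overline k}$ is finite-dimensional.
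Since purely inseparable extensions do not change Chow groups, we then have
$M_{k_1} = N_+ \oplus N_-$ with $N_+$ even and $N_-$ odd for some finite Galois
extension $k_1$ of $k$.
Let $N'_\pm$ be $N_\pm$ regarded as a motive over $k$.
Then $(N'_\pm)_{k_1}$ is the direct sum of the conjugates of $N_\pm$.
Extension of scalars is faithful, so $N'_+$ is even and $N'_-$ is odd.
Since $M$ is a direct summand of $N'_+ \oplus N'_-$, it is finite-dimensional by (F1).
The converse is clear.
\end{proof}

For $p$ a prime or $0$, and $0 \le n \le \infty$, we denote by $\FD(p,n)$ the statement
that $h(X)$ is a finite-dimensional Chow motive for every smooth projective variety $X$
of dimension at most $n$ over a field of characteristic $p$.
Every variety is defined over a finitely generated field.
By Lemma~\ref{l:field} it is thus enough to verify $\FD(p,n)$ over a single algebraically
closed field of characteristic $p$ and infinite transcendence degree.
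In particular $\FD(0,\infty)$ is the Kimura--O'Sullivan conjecture over $\bC$.

Let $X$ be a smooth projective variety of dimension $n$.
We write $L$ both for an ample divisor class on $X$ and for the correspondence
$h(X)(-1) \to h(X)$ given by multiplication with it, and we use the same letter on
subvarieties of $X$.
The hard Lefschetz theorem \cite[4.1.1]{Del80} states that
\begin{equation}\label{e:HL}
L^{n-j}:H^j(X) \to H^{2n-j}(X)
\end{equation}
is an isomorphism for $j \le n$.
The \emph{standard conjecture of Lefschetz type} $B(X)$ asserts that for every $L$ and
every $j < n$ there is a correspondence
\begin{equation*}
\theta_j:h(X)(n-j) \to h(X)
\end{equation*}
which acts on $H^{2n-j}(X)$ as the inverse of \eqref{e:HL} and on the other cohomology
groups as $0$.
The symbol $\theta_j$ will always denote a correspondence with these properties.
Given $B(X)$, the projector $\pi_j$ onto $H^j(X)$ is induced by $\theta_jL^{n-j}$ for
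$j < n$.
It is then algebraic for $j > n$ by transposition, and for $j = n$ by subtraction.
This is the \emph{standard conjecture of K\"unneth type} $C(X)$.
By \cite[\S 2]{Kle68}, $B(X)$ is equivalent to the algebraicity of the operator $\Lambda$
of degree $-2$ defined by the Lefschetz decomposition, which satisfies
\begin{equation}\label{e:Lambda}
L\Lambda L = L
\end{equation}
on cohomology.

If $k'$ is any extension of $k$, then $\theta_j$ exists over $k$ as soon as it exists
over $k'$.
Indeed spreading out and specialising gives a $\theta_j$ over $\overline k$, and the
average of its conjugates is again a $\theta_j$.

\section{Finite-dimensional complexes}\label{s:cx}

We show here that the differentials of a finite-dimensional complex are split, up to
tensor nilpotence.
Throughout the section $\sA$ is a pseudo-abelian rigid tensor category with
$\End(\I) = \Q$.
The homotopy category $\Kb(\sA)$ of bounded complexes is a tensor category, with symmetry
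given by the Koszul rule.

\begin{defn}
A morphism $f:M \to N$ is \emph{split} if $fsf = f$ for some $s:N \to M$.
It is \emph{split up to tensor nilpotence} if $fsf - f$ is tensor nilpotent for some $s$.
\end{defn}

In a pseudo-abelian category, a morphism is split if and only if it is a projection
onto a direct summand followed by an embedding as a direct summand.

\begin{lem}\label{l:minimal}
Let $C$ be a bounded complex of finite-dimensional objects of $\sA$.
Then $C$ is a direct sum of complexes $C' \oplus C''$, where $C''$ is contractible and
the differentials of $C'$ lie in $\sN$.
\end{lem}

\begin{proof}
We argue by induction on the sum of the lengths of the $C^i$ in
$\sA_{\mathrm{fd}}/\sN$.
Suppose that $d:C^i \to C^{i+1}$ does not lie in $\sN$.
By (F4) there is an $s$ with $dsd \equiv d$ modulo $\sN$.
Then $sd$ is a non-zero idempotent modulo $\sN$, and by (F3) it is congruent to an
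idempotent $e$ of $C^i$.
Write $e = uv$ with $u:A \to C^i$ and $v:C^i \to A$ such that $vu = 1_A$.
The endomorphism $vsdu$ of $A$ is congruent to $1_A$, and hence invertible.
If we put $r = (vsdu)^{-1}vs$, then $rdu = 1_A$.

Let $D$ be the complex $A \xrightarrow{1} A$ in degrees $i$ and $i+1$.
Then $(u,du):D \to C$ and $(rd,r):C \to D$ are morphisms of complexes with composite
$1_D$.
The contractible complex $D$ is thus a direct summand of $C$.
Since $A$ is non-zero modulo $\sN$, the induction hypothesis applies to its complement.
\end{proof}

\begin{prop}\label{p:complex}
Let $C$ be a bounded complex of finite-dimensional objects of $\sA$ which is
finite-dimensional as an object of $\Kb(\sA)$.
Then every differential of $C$ is split up to tensor nilpotence.
\end{prop}

\begin{proof}
The differentials of a contractible complex are split by a contracting homotopy.
By Lemma~\ref{l:minimal} it is thus enough to show that if the differentials of $C$ lie
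in $\sN$, then they are tensor nilpotent.

In that case the components of any null-homotopic endomorphism of $C$ lie in $\sN$.
By (F3), such endomorphisms form a nilpotent ideal in the ring of endomorphisms of the
complex $C$.
Idempotents of $C$ in $\Kb(\sA)$ therefore lift to idempotents of the complex, and we
have a decomposition of complexes
\begin{equation*}
C = C_+ \oplus C_-
\end{equation*}
with $C_+$ even and $C_-$ odd in $\Kb(\sA)$.

For some $N$ the antisymmetriser of $C_+^{\otimes N}$ is null-homotopic.
The differentials of $C_+^{\otimes N}$ lie in $\sN$, and hence so do the components of
the antisymmetriser.
Its component of degree $Ni$ preserves the direct summand $(C_+^i)^{\otimes N}$.
By the Koszul rule it acts there as the antisymmetriser in $\sA$ if $i$ is even, and as
the symmetriser in $\sA$ if $i$ is odd.
By (F3), an idempotent of $(C_+^i)^{\otimes N}$ which lies in $\sN$ is $0$.
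Thus $C_+^i$ is even for $i$ even and odd for $i$ odd.
In the same way $C_-^i$ is odd for $i$ even and even for $i$ odd.
The differentials of $C_+$ and $C_-$ are then tensor nilpotent by (F2).
\end{proof}

\section{Nearby cycles}\label{s:near}

In this section we construct the complex \eqref{e:intro} and apply
Proposition~\ref{p:complex} to it.
We begin by stating the results on triangulated categories of motives that are used.

Let $k$ be an algebraically closed field, and put $R = k[[t]]$ and $K = k((t))$.
For a quasi-projective scheme $S$ over $R$ or over a field, denote by $\sD(S)$ the tensor
triangulated category of constructible \'etale motives over $S$ with rational
coefficients.
These categories have the six operations, with localisation triangles, proper base
change, the projection formula, Chern classes and the projective bundle formula
\cite{Ayo07b,Ayo14,CD19}.
If $a:S \to \Spec(F)$ is a projective scheme over a field $F$, we write $\Gamma(S)$ for
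$a_*\I$.
The category $\sD(F)$ is Voevodsky's category of geometric motives, and there is a fully
faithful tensor functor $\sM(F) \to \sD(F)$ which sends $h(X)$ to $\Gamma(X)$, compatibly
with pullback along morphisms of varieties \cite{Voe00,CD19}.
We regard it as an inclusion, and keep our normalisation of twists.
Thus $\I(-1)$ denotes the object usually written $\Q(-1)[-2]$.

For $F$ perfect we have Bondarko's \emph{weight complex functor}
\begin{equation*}
W:\sD(F) \to \Kb(\sM(F)).
\end{equation*}
It is triangulated and conservative, and its restriction to $\sM(F)$ is the embedding in
degree $0$ \cite{Bon10,Bon11}.
It is a tensor functor by a theorem of Aoki \cite{Aok20}.

Denote generic and special fibres over $R$ by the subscripts $\eta$ and $\sigma$.
For each quasi-projective $R$-scheme $S$, Ayoub has constructed a triangulated
\emph{nearby cycles functor} $\Psi_S:\sD(S_\eta) \to \sD(S_\sigma)$ and a morphism
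\begin{equation*}
\alpha_S(M):M_\sigma \to \Psi_S(M_\eta),
\end{equation*}
natural in $M$ in $\sD(S)$, with the following properties.
See \cite[Chapitre~3]{Ayo07b} for characteristic $0$, \cite[\S 10]{Ayo14} for the general
case, and also the account in \cite{Pre23}.
\begin{itemize}
\item[(N1)] Let $g:S' \to S$ be an $R$-morphism.
If $g$ is smooth then $g_\sigma^*\Psi_S \iso \Psi_{S'}g_\eta^*$, and if $g$ is projective
then $\Psi_Sg_{\eta*} \iso g_{\sigma*}\Psi_{S'}$.
These isomorphisms are compatible with $\alpha_S$ and $\alpha_{S'}$.
\item[(N2)] For $S = \Spec(R)$, the functor $\Psi = \Psi_S:\sD(K) \to \sD(k)$ is a tensor
functor, and $\alpha_S(\I)$ is an isomorphism.
\end{itemize}
It follows that $\alpha_S(\I)$ is an isomorphism on the open subset of $S_\sigma$ where
$S$ is smooth over $R$.
In particular
\begin{equation}\label{e:constant}
\Psi(h(X_K)) \simeq h(X)
\end{equation}
for every smooth projective $k$-variety $X$.

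Let $\sQ$ be the conic $xy = tw^2$ in $\bP^2_R$.
It is smooth over $R$ except at the point $o = (0:0:1)$ of its special fibre.
Consider the morphism
\begin{equation*}
\pi:\sQ \to \bP^1_R, \qquad (x:y:w) \mapsto (z:w) = (x+y:w).
\end{equation*}
Since $\sQ$ has the equation $x^2 - zx + tw^2 = 0$, the morphism $\pi$ is finite and flat
of degree $2$, with branch locus $z^2 = 4tw^2$.
In every characteristic the branch locus is finite over $R$, and its only closed point is
the point $0 = (0:1)$ of $\bP^1_k$.
The special fibre $\sQ_\sigma$ consists of two lines meeting at $o$, each of which is
mapped isomorphically to $\bP^1_k$.

Let $X$ be a smooth projective $k$-variety, and $f:X \to \bP^1_k$ be a morphism which is
smooth along its fibre $i:Y \to X$ above $0$.
Then $f$ is smooth above an open neighbourhood $V$ of $0$, and $V_R$ contains the branch
locus of $\pi$.
Put
\begin{equation*}
\sX = X_R \times_{\bP^1_R} \sQ.
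\end{equation*}
The projection $q:\sX \to \sQ$ is smooth above $V_R$, and the projection $\sX \to X_R$ is
\'etale above the complement of the branch locus.
Thus $\sX$ is smooth over $R$ outside $q^{-1}(o) = Y$.
Its special fibre is the union of two copies of $X$ which meet along $Y$.
Its generic fibre
\begin{equation*}
X' = \sX_\eta
\end{equation*}
is a smooth projective $K$-variety, finite and flat of degree $2$ over $X_K$.
Pullback and push forward along $X' \to X_K$ give a decomposition
\begin{equation}\label{e:Prym}
h(X') = h(X_K) \oplus P(f)
\end{equation}
in $\sM(K)$.
We call $P(f)$ the \emph{Prym motive} of $f$.

\begin{prop}\label{p:limit}
The object $W\Psi(h(X'))$ of $\Kb(\sM(k))$ is isomorphic to a complex
\begin{equation}\label{e:three}
h(Y)(-1) \longrightarrow h(X) \oplus h(X) \xrightarrow{(i^*,-i^*)} h(Y)
\end{equation}
in degrees $-1$, $0$, $1$.
\end{prop}

\begin{proof}
The cone of $\alpha_{\sQ}(\I)$ vanishes away from $o$.
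By localisation it is the push forward from $o$ of an object $\Phi$ of $\sD(k)$.
Similarly the cone of $\alpha_{\sX}(\I)$ is the push forward of its restriction to $Y$.
Since $q$ is smooth in a neighbourhood of $Y$, this restriction is by (N1) the pullback
of $\Phi$ along $Y \to \Spec(k)$.
Pushing forward to $\Spec(k)$, and using (N1) and the projection formula, we obtain a
distinguished triangle
\begin{equation}\label{e:vanishing}
\Gamma(\sX_\sigma) \to \Psi(h(X')) \to h(Y) \otimes \Phi \to \Gamma(\sX_\sigma)[1].
\end{equation}
The closed cover of $\sX_\sigma$ by the two copies of $X$ gives a distinguished triangle
\begin{equation}\label{e:MV}
\Gamma(\sX_\sigma) \to h(X) \oplus h(X) \xrightarrow{(i^*,-i^*)} h(Y) \to
\Gamma(\sX_\sigma)[1].
\end{equation}

To determine $\Phi$, take for $f$ the identity of $\bP^1$, so that $\sX = \sQ$ and $Y$ is
a point.
Then \eqref{e:MV} shows that
\begin{equation*}
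\Gamma(\sQ_\sigma) \simeq \I \oplus \I(-1) \oplus \I(-1).
\end{equation*}
Write $b:\sQ \to \Spec(R)$ for the structural morphism and $\alpha$ for
$\alpha_{\Spec(R)}$.
The first arrow of \eqref{e:vanishing} is now $\alpha(b_*\I)$.
The section $(1:0:0)$ lies in the smooth locus of $b$, and so is a Cartier divisor.
The unit and the class of this divisor define a morphism
\begin{equation*}
\gamma:\I \oplus \I(-1) \to b_*\I
\end{equation*}
in $\sD(R)$, and $\gamma_\eta$ is an isomorphism by the projective bundle formula.
By naturality
\begin{equation*}
\alpha(b_*\I) \circ \gamma_\sigma = \Psi(\gamma_\eta) \circ \alpha(\I \oplus \I(-1)),
\end{equation*}
and $\alpha(\I \oplus \I(-1))$ is an isomorphism by (N1) and (N2) applied to $\bP^1_R$.
Thus $\alpha(b_*\I)$ is the projection onto a direct summand isomorphic to
$\I \oplus \I(-1)$.
There are no non-zero morphisms between the Chow motives $\I$ and $\I(-1)$, so the
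complementary summand is $\I(-1)$.
Hence $\Phi \simeq \I(-1)[1]$.

For arbitrary $f$ it now follows from \eqref{e:vanishing} that $\Psi(h(X'))$ is the cone
of a morphism $h(Y)(-1) \to \Gamma(\sX_\sigma)$.
By \eqref{e:MV}, $W(\Gamma(\sX_\sigma))$ is isomorphic to the complex in degrees $0$ and
$1$ with differential $(i^*,-i^*)$.
The cone of any morphism to this complex from $h(Y)(-1)$ in degree $0$ has the form
\eqref{e:three}.
\end{proof}

\begin{thm}\label{t:split}
Let $X$ be a smooth projective variety over an algebraically closed field $k$, and
$f:X \to \bP^1$ be a morphism which is smooth along its fibre $i:Y \to X$ above $0$.
Suppose that the Chow motive $P(f)$ is finite-dimensional.
\begin{enumerate}
\item\label{i:splithom}
If $X$ and $Y$ satisfy the sign conjecture, then $i^*:h(X) \to h(Y)$ is split in
$\Mhom(k)$.
\item\label{i:splitnil}
If the Chow motives $h(X)$ and $h(Y)$ are finite-dimensional, then $i^*$ is split up to
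tensor nilpotence in $\sM(k)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\sA$ be $\Mhom(k)$ in case \ref{i:splithom} and $\sM(k)$ in case \ref{i:splitnil}.
Then $h(X)$ and $h(Y)$ are finite-dimensional in $\sA$.
Denote by $T$ the composite tensor functor
\begin{equation*}
\sM(K) \to \sD(K) \xrightarrow{\Psi} \sD(k) \xrightarrow{W} \Kb(\sM(k)) \to \Kb(\sA).
\end{equation*}
By \eqref{e:constant} and \eqref{e:Prym}, $T(h(X'))$ is the direct sum of $h(X)$ in degree
$0$ and $T(P(f))$, and hence is finite-dimensional.
By Propositions~\ref{p:limit} and \ref{p:complex}, the morphism $d = (i^*,-i^*)$ is split
up to tensor nilpotence in $\sA$.
Choose $s$ with $dsd - d$ tensor nilpotent, and let $s_1$ and $s_2$ be its components.
Restricting to the first summand $h(X)$ shows that
\begin{equation*}
i^*(s_1 - s_2)i^* - i^*
\end{equation*}
is tensor nilpotent.
In case \ref{i:splithom} it is therefore $0$.
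\end{proof}

\section{Pencils}\label{s:pencil}

This section prepares the application of Theorem~\ref{t:split} to pencils of hyperplane
sections.

Let $X$ be a connected smooth variety of dimension $n \ge 1$ over an algebraically closed
field $k$, embedded as a closed subvariety of a projective space, with hyperplane class
$L$.
Let $i:Y \to X$ be a smooth hyperplane section, and $c:Z \to Y$ be the transversal
intersection of $Y$ with a second hyperplane.
Such a $Z$ exists by Bertini's theorem, and it is empty if $n = 1$.
The pencil spanned by the two hyperplanes defines a morphism
\begin{equation*}
f:\widetilde X \to \bP^1
\end{equation*}
from the blow-up of $X$ along $Z$.
We choose the coordinate on $\bP^1$ so that $Y$ is the fibre above $0$.
Then $f$ is smooth along $Y$.
The exceptional divisor $Z \times \bP^1$ meets $Y$ transversally in $Z$.
With the usual decomposition of the motive of a blow-up, restriction from $\widetilde X$
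to $Y$ is thus
\begin{equation}\label{e:g}
g = (i^*,c_*):h(\widetilde X) = h(X) \oplus h(Z)(-1) \to h(Y).
\end{equation}
We have $i_*i^* = L$ on $X$ and $c_*c^* = L$ on $Y$.
By the weak Lefschetz theorem, $i^*$ is injective on $H^j(X)$ for $j \le n-1$ and
bijective for $j \le n-2$, and $c^*i^*$ is bijective on $H^j(X)$ for $j \le n-3$.

\begin{lem}\label{l:Prym}
The cohomology of $P(f)$ is concentrated in degree $n$.
\end{lem}

\begin{proof}
We extend scalars to an algebraic closure of $K$.
Write $\pi_*\Q_\ell = \Q_\ell \oplus \sF$, where $\sF$ is the kernel of the trace.
The sheaf $\sF$ on $\bP^1$ is lisse outside the non-empty finite set $\Sigma$ of branch
points, and its stalks on $\Sigma$ are $0$.
Since a smooth conic has genus $0$, we have $H^*(\bP^1,\sF) = 0$.
By proper base change, the cohomology of $P(f)$ is $H^*(\widetilde X,f^*\sF)$.

Let $D$ be the union of $Z \times \bP^1$ and $f^{-1}(\Sigma)$ in $\widetilde X$.
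The restriction of $f^*\sF$ to $D$ is supported on $Z \times \bP^1$, so its cohomology is
$H^*(Z) \otimes H^*(\bP^1,\sF) = 0$.
If $U$ is the complement of $D$, it follows that
\begin{equation*}
H^j(\widetilde X,f^*\sF) = H^j_c(U,f^*\sF).
\end{equation*}
Now $U$ is the complement in $X$ of the hyperplane sections indexed by $\Sigma$.
It is thus smooth and affine, and $f^*\sF$ is lisse on it.
By Artin's vanishing theorem and duality, these groups are $0$ for $j < n$.
They are $0$ for $j > n$ because the Betti numbers both of $\widetilde X$ and of its
double cover satisfy Poincar\'e duality.
\end{proof}

\begin{lem}\label{l:retraction}
Let $0 \le j \le n-1$.
Suppose that $g$ is split in $\Mhom(k)$, and if $j \ge 2$ that $\theta_{j-2}$ exists for
$X$.
Then there is a correspondence $r:h(Y) \to h(X)$ such that $ri^*$ is the identity on
$H^j(X)$.
\end{lem}

\begin{proof}
Let $s$ be a correspondence with $gsg = g$ on cohomology, and let $a:h(Y) \to h(X)$ and
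$b:h(Y) \to h(Z)(-1)$ be its components.
By \eqref{e:g} we have
\begin{equation}\label{e:ab}
i^*ai^* + c_*bi^* = i^*
\end{equation}
on $H^j(X)$.
If $j < 2$ the second term is $0$, because it factors through $H^{j-2}(Z)$.
Since $i^*$ is injective on $H^j(X)$, we may then take $r = a$.

If $j \ge 2$, put $u = \theta_{j-2}L^{n-j}i_*c_*:h(Z) \to h(X)$.
Then $uc^*i^* = \theta_{j-2}L^{n-j+2}$ is the identity on $H^{j-2}(X)$.
Since $c^*i^*$ is bijective in this degree, $c^*i^*u$ is the identity on $H^{j-2}(Z)$.
Hence
\begin{equation*}
c_* = c_*c^*i^*u = i^*Lu
\end{equation*}
on $H^{j-2}(Z)$.
Substituting in \eqref{e:ab} and using the injectivity of $i^*$ shows that we may take
$r = a + Lub$.
\end{proof}

\section{The standard conjectures}\label{s:std}

We now deduce the Lefschetz standard conjecture from the results of the last two sections.
The first theorem separates the two ways in which finite-dimensionality is used.

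After replacing a projective embedding of $X$ by a multiple, there exists a Lefschetz
pencil of hyperplane sections of $X$ \cite[XVII]{SGA7}.
Let $F$ be the function field of its base $\bP^1$, and $i:Y \to X_{\overline F}$ be its
geometric generic member.
For $n = \dim X \ge 2$, the invariants of the monodromy are given by
\cite[4.1 and 4.3]{Del80}
\begin{equation}\label{e:invariants}
H^{n-1}(Y)^{\Aut(\overline F/F)} = i^*H^{n-1}(X).
\end{equation}

\begin{thm}\label{t:general}
Let $k$ be an algebraically closed field and $n \ge 0$ be an integer.
Suppose that the following conditions hold:
\begin{enumerate}
\renewcommand{\theenumi}{(\alph{enumi})}
\item\label{i:sign}
every smooth projective $k$-variety of dimension at most $n$ satisfies the sign
conjecture;
\item\label{i:pure}
if $M$ is a direct summand of the Chow motive of a smooth projective variety of dimension
at most $n$ over an extension of $k$, and the cohomology of $M$ is concentrated in a
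single degree, then $M$ is finite-dimensional.
\end{enumerate}
Then $B(X)$ holds for every smooth projective $k$-variety $X$ of dimension at most $n$.
\end{thm}

\begin{proof}
The result is clear for $n \le 1$.
By induction we may suppose that $X$ is connected of dimension $n \ge 2$, and that $B$
holds for $k$-varieties of smaller dimension.
Replacing $L$ by a multiple, we may suppose that it is the class of the members of a
Lefschetz pencil $\widetilde X \to \bP^1$.

Let $k'$ be an algebraically closed extension of $k$, and $Y$ be a smooth member of the
pencil over $k'$ which satisfies the sign conjecture.
Choose the coordinate on $\bP^1_{k'}$ so that $Y$ lies above $0$.
The associated Prym motive is finite-dimensional by Lemma~\ref{l:Prym} and \ref{i:pure},
and $\widetilde X_{k'}$ satisfies the sign conjecture by \ref{i:sign}.
Thus \eqref{e:g} is split in $\Mhom(k')$ by Theorem~\ref{t:split}\ref{i:splithom}.
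Suppose that $j \le n-1$ and that $\theta_0,\dots,\theta_{j-1}$ have been constructed for
$X$.
Then Lemma~\ref{l:retraction} gives a correspondence $r:h(Y) \to h(X_{k'})$ with
\begin{equation}\label{e:r}
ri^* = 1 \text{ on } H^j(X), \qquad i_*r^t = 1 \text{ on } H^{2n-j}(X),
\end{equation}
the second equality being the transpose of the first.
We use this to construct the $\theta_j$ in increasing order of $j$.

Suppose first that $j \le n-2$.
Take $k' = k$ and for $Y$ any smooth member.
By induction $B(Y)$ holds, and in particular $Y$ satisfies the sign conjecture.
Write $\theta^Y_j$ for the correspondence given by $B(Y)$, and put
\begin{equation*}
\theta_j = r\,\theta^Y_j\,r^t.
\end{equation*}
It acts as $0$ except on $H^{2n-j}(X)$.
Since $i^*$ is bijective in degree $j$, we have $i^*r = 1$ on $H^j(Y)$.
Hence on $H^{2n-j}(X)$
\begin{equation*}
L^{n-j}\theta_j = i_*L^{n-1-j}i^*r\,\theta^Y_j\,r^t = i_*r^t = 1,
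\end{equation*}
as required.

Suppose now that $j = n-1$.
Take $k' = \overline F$ and for $Y$ the geometric generic member.
For $m \le n-2$ the correspondence
\begin{equation*}
i^*\theta_m\,i_*L^{n-1-m}
\end{equation*}
induces the projector onto $H^m(Y)$, because $H^m(Y) = i^*H^m(X)$.
By transposition and subtraction, all the K\"unneth projectors $\pi^Y_m$ of $Y$ are
algebraic.
Thus $Y$ satisfies the sign conjecture, and there is an $r$ satisfying \eqref{e:r}.

The variety $Y$ and the embedding $i$ are defined over $F$, and $\Aut(\overline F/F)$ acts
trivially on $H^*(X)$ and on $\Q_\ell(1)$.
Each of the finitely many conjugates of $r$ therefore satisfies \eqref{e:r}.
Replacing $r$ by their average, we may suppose that it is invariant.
Then $r^t$ sends $H^{n+1}(X)$ into the invariants in $H^{n-1}(Y)$.
By \eqref{e:invariants} and \eqref{e:r}, $i^*r$ is the identity on these invariants.
Hence on $H^{n+1}(X)$
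\begin{equation*}
Lrr^t = i_*i^*rr^t = i_*r^t = 1.
\end{equation*}
It follows that $r\,\pi^Y_{n-1}\,r^t$ is a $\theta_{n-1}$ over $\overline F$.
As noted at the end of Section~\ref{s:prelim}, there is then a $\theta_{n-1}$ over $k$.
\end{proof}

\begin{thm}\label{t:main}
Let $p$ be a prime or $0$, and suppose that $\FD(p,n)$ holds.
Then the standard conjectures $B(X)$ and $C(X)$ hold, for $\ell$-adic cohomology with any
$\ell \ne p$, for every smooth projective variety $X$ of dimension at most $n$ over a field
of characteristic $p$.
\end{thm}

\begin{proof}
We may suppose that $n$ is finite and the ground field is algebraically closed.
A variety with finite-dimensional Chow motive satisfies the sign conjecture, and by (F1)
the direct summands of its motive are finite-dimensional.
Thus Theorem~\ref{t:general} applies, and $C(X)$ follows from $B(X)$.
\end{proof}

\begin{thm}\label{t:finite}
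Let $p$ be a prime, and suppose that there are no phantoms for $\ell$-adic cohomology over
fields of characteristic $p$.
Then $B(X)$ holds for $\ell$-adic cohomology for every smooth projective variety $X$ over
an algebraic extension of $\bF_p$.
\end{thm}

\begin{proof}
We apply Theorem~\ref{t:general} with $k = \overline{\bF}_p$.
The K\"unneth projectors of smooth projective varieties over $k$ are algebraic by Katz and
Messing \cite{KM74}, which gives \ref{i:sign}.
If the cohomology of a Chow motive $M$ has dimension $b$ and is concentrated in a single
degree, then either $\bigwedge^{b+1}M$ or $\Sym^{b+1}M$ has zero cohomology, and so is $0$.
This gives \ref{i:pure}.
\end{proof}

\begin{cor}\label{c:char0}
Suppose that every Chow motive over $\bC$ is finite-dimensional.
\begin{enumerate}
\item\label{i:D}
Over every field $k$ of characteristic $0$, homological and numerical equivalence
coincide.
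The category $\Mhom(k)$ is semisimple abelian, and is its own super Tannakian hull.
\item\label{i:var}
The variational Hodge conjecture holds: if $a:X \to S$ is a smooth projective morphism to
a connected smooth complex variety, then a global section of $R^{2r}a_*\Q$ which is
algebraic on one fibre is algebraic on every fibre.
\item\label{i:ab}
The Hodge conjecture holds for every complex abelian variety.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{t:main}, $B(X)$ holds for every $X$ in characteristic $0$.
Over $\bC$ it then holds for Betti cohomology by the comparison theorem.
In characteristic $0$, $B(X)$ and the Hodge--Riemann relations imply that homological and
numerical equivalence coincide on $X$ \cite[\S 3]{Kle68}.
Numerical motives form a semisimple abelian category \cite{Jan92}, and an abelian
pseudo-Tannakian category is its own hull \cite[\S 10]{OS20}.
This gives \ref{i:D}.
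The statements \ref{i:var} and \ref{i:ab} hold unconditionally with motivated classes in
place of algebraic ones \cite[Th\'eor\`emes 0.5 and 0.6.2]{And96}, and every motivated class
is algebraic when $B(X)$ holds for all $X$.
\end{proof}

It is known that finite-dimensionality and the standard conjectures together imply
conservativity (see \cite{Ayo17,Wil18}).
We recall the argument, in which the second hypothesis can now be dropped.

\begin{cor}\label{c:cons}
The following conditions are equivalent:
\begin{enumerate}
\renewcommand{\theenumi}{(\alph{enumi})}
\item\label{i:consFD}
every Chow motive over $\bC$ is finite-dimensional;
\item\label{i:conscons}
over every field $k$ of characteristic $0$ the sign conjecture holds and the $\ell$-adic
realisation functor on $\sD(k)$ is conservative.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that \ref{i:consFD} holds.
The sign conjecture follows from Lemma~\ref{l:field}.
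Let $M$ be an object of $\sD(k)$ with zero realisation.
The weight spectral sequence converging to the cohomology of $M$ has as first page the
complex $H(W(M))$, and for weight reasons it degenerates at the second page
\cite[\S 2.4]{Bon10}.
Thus $H(W(M))$ is acyclic.
By Lemma~\ref{l:minimal} we may represent $W(M)$ by a complex with numerically trivial
differentials, and by Corollary~\ref{c:char0}\ref{i:D} these act as $0$ on cohomology.
The terms of this complex then have zero cohomology, and being finite-dimensional they
are $0$.
Since $W$ is conservative, $M = 0$.

Conversely suppose that \ref{i:conscons} holds, and let $X$ be a smooth projective variety
over $\bC$.
Let $e$ be an endomorphism of the Chow motive $h(X)$ which induces the projector onto the
even cohomology.
For every $\lambda$ in $\Q$ other than $0$ and $1$, the endomorphism $e - \lambda$ is
invertible by conservativity, and more generally so is $\varphi(e)$ for every $\varphi$ in
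$\Q[T]$ with $\varphi(0)\varphi(1) \ne 0$.
To obtain an idempotent from $e$ we argue as follows.
There are no phantoms in characteristic $0$, so that as in the proof of
Theorem~\ref{t:finite}, Theorem~\ref{t:general} gives $B$ over $\bC$.
Hence $\Mhom(\bC)$ is semisimple.
We show by induction on $n = \dim X$ that $h(X)$ is finite-dimensional, the case $n = 0$
being clear.
Let $Y$ be a smooth hyperplane section.
By the weak Lefschetz theorem and semisimplicity, the part of $h(X)$ in $\Mhom(\bC)$ of
degree other than $n$ is a direct summand of $h(Y) \oplus h(Y)(-1)$.
By induction and (F3) it is thus the image of a finite-dimensional Chow motive $N$.
Its embedding and projection lift to morphisms $N \to h(X) \to N$ whose composite is
invertible by (F3).
Hence $h(X) \simeq N \oplus N'$, where the cohomology of $N'$ is concentrated in degree
$n$.
Since there are no phantoms, $N'$ is finite-dimensional.
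\end{proof}

\section{Smash nilpotence}\label{s:smash}

So far only the first part of Theorem~\ref{t:split} has been used.
In this section we apply the second part to Voevodsky's conjecture.

A cycle in $\CH^r(X)$ is \emph{smash nilpotent} if it is tensor nilpotent as a morphism
$\I \to h(X)(r)$.
This may be checked after extension of scalars, so we work over an algebraically closed
field $k$, of characteristic $p \ge 0$.
Denote by $\sC$ the category of finite-dimensional Chow motives over $k$ modulo tensor
nilpotent morphisms.
The functor $H$ factors through $\sC$.
By (F3), $\sC$ is pseudo-abelian, and an endomorphism in $\sC$ which induces the identity
on cohomology is invertible.
It follows that if one object of $\sC$ is isomorphic in $\Mhom(k)$ to a direct summand of
another, then the same holds in $\sC$.

\begin{lem}\label{l:factor}
Let $g:M \to N$ be a split morphism in $\sC$, and let $u:M' \to M$ and $v:M \to M'$ be
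morphisms with $H(guv) = H(g)$.
Then $g$ factors through $gu$ in $\sC$, and $gu$ is split.
\end{lem}

\begin{proof}
Let $gsg = g$.
Then $e = sg$ is an idempotent with $ge = g$ and $H(euve) = H(e)$.
Thus $euve$ has an inverse $w$ in $e\End(M)e$, and
\begin{equation*}
gu(vw) = g(euve)w = ge = g.
\end{equation*}
Further $gu(vws)gu = gsgu = gu$.
\end{proof}

\begin{prop}\label{p:Gysin}
Suppose that $\FD(p,n)$ holds.
Let $X$ be a connected smooth projective $k$-variety of dimension $d$ with
$1 \le d \le n$, and $i:Y \to X$ be a smooth hyperplane section, of class $L$.
Then in $\sC$ the morphism $L:h(X)(-1) \to h(X)$ is split, and $i_*:h(Y)(-1) \to h(X)$
factors through it.
\end{prop}

\begin{proof}
By the weak and hard Lefschetz theorems, $i^*$ is surjective on cohomology except in
degree $d-1$, and $H^*(Y) = \Img i^* \oplus \Ker i_*$.
On cohomology we thus have $\Ker L = \Ker i^*$ and $\Img L = \Img i_*$.
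By Theorem~\ref{t:main} the operator $\Lambda$ is induced by a correspondence, and
\eqref{e:Lambda} gives
\begin{equation}\label{e:Lambdai}
i^*\Lambda i_*i^* = i^*, \qquad i_*i^*\Lambda i_* = i_*
\end{equation}
on cohomology.

Choose a pencil containing $Y$ as in Section~\ref{s:pencil}.
The morphism $g$ of \eqref{e:g} is split in $\sC$ by
Theorem~\ref{t:split}\ref{i:splitnil}.
On cohomology $g$ has the same image as $i^*$, because in degree $d-1$
\begin{equation*}
c_*H^{d-3}(Z) = c_*c^*i^*H^{d-3}(X) = i^*LH^{d-3}(X).
\end{equation*}
By \eqref{e:Lambdai}, Lemma~\ref{l:factor} thus applies to $g$, with $u$ the embedding of
$h(X)$ into $h(\widetilde X)$ and $v = \Lambda i_*g$.
It shows that $gu = i^*$ is split in $\sC$, and hence so is its transpose $i_*$.
The result follows by applying Lemma~\ref{l:factor} to $i_*$, with $u = i^*$ and
$v = \Lambda i_*$.
\end{proof}

\begin{thm}\label{t:smash}
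Suppose that $\FD(p,n)$ holds.
Let $X$ be a smooth projective $k$-variety of dimension $d \le n$ with an ample class $L$.
Then for $0 \le 2m \le d$ the homomorphism
\begin{equation*}
L^{d-2m}:\CH^m(X) \to \CH^{d-m}(X)
\end{equation*}
is surjective modulo smash nilpotent cycles.
\end{thm}

\begin{proof}
We argue by induction on $d - 2m$, and may suppose that $X$ is connected and $2m < d$.
Then $\CH^{d-m}(X)$ is spanned over $\Q$ by the classes of smooth subvarieties
\cite[\S 5]{Kle69}.
Let $V$ be such a subvariety.
Since $2\dim V < d$, it is contained in a smooth hyperplane section $i:Y \to X$ for the
embedding defined by some multiple of $L$ \cite{KA79}.
By induction, the class of $V$ on $Y$ is congruent modulo smash nilpotent cycles to
$L^{d-1-2m}\beta$ for some $\beta$ in $\CH^m(Y)$.
Its class on $X$ is then congruent to $L^{d-1-2m}i_*\beta$.
By Proposition~\ref{p:Gysin}, $i_*\beta$ is congruent to $L\beta'$ for some $\beta'$ in
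$\CH^m(X)$.
\end{proof}

\begin{cor}\label{c:onecycles}
Suppose that $\FD(p,n)$ holds.
Then every numerically trivial $1$-cycle on a smooth projective variety of dimension at
most $n$ in characteristic $p$ is smash nilpotent.
In particular $\FD(p,3)$ implies Voevodsky's conjecture for threefolds in
characteristic $p$.
\end{cor}

\begin{proof}
Numerically trivial divisors and $0$-cycles have an algebraically trivial multiple, and
algebraically trivial cycles are smash nilpotent \cite{Voe95,Voi96}.
Let $X$ be connected of dimension $d \ge 2$.
By Theorem~\ref{t:smash}, any $1$-cycle on $X$ is congruent modulo smash nilpotent cycles
to $L^{d-2}D$ for a divisor class $D$.
If the cycle is numerically trivial, then $L^{d-1}D$ and $L^{d-2}D^2$ have degree $0$.
By the Hodge index theorem $D$ is then numerically trivial, and hence smash nilpotent.
\end{proof}

\begin{cor}\label{c:negative}
Suppose that $\FD(p,\infty)$ holds.
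If the cohomology of a Chow motive $M$ over $k$ lies in negative degrees, then every
morphism $\I \to M$ is tensor nilpotent.
\end{cor}

\begin{proof}
By Theorem~\ref{t:main} and (F3), for each $X$ we may choose a decomposition
$h(X) = \bigoplus_j h^j(X)$ in $\sC$ such that $h^j(X)$ has cohomology $H^j(X)$.
In $\Mhom(k)$, and hence in $\sC$, the motive $M$ is a direct summand of a direct sum of
motives $h^j(X)(r)$ with $j < 2r$.
It is thus enough to show that
\begin{equation}\label{e:negative}
\Hom_{\sC}(\I,h^j(X)(r)) = 0 \quad \text{for } j < 2r.
\end{equation}
We argue by induction on the dimension $d$ of $X$, which we may suppose connected.
The case $d = 0$ is clear.
Let $i:Y \to X$ be a smooth hyperplane section.
For $j < d$, the correspondence $\theta_ji_*L^{d-1-j}$ is left inverse to $i^*$ on
$H^j(X)$, so that $h^j(X)$ is a direct summand of $h^j(Y)$.
By duality, for $j > d$ it is a direct summand of $h^{j-2}(Y)(-1)$.
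This gives \eqref{e:negative} for $j \ne d$.

Suppose that $j = d < 2r$.
By Proposition~\ref{p:Gysin} we have $h(X) = I \oplus N$ in $\sC$, where the image $I$ of
$L$ is a direct summand of $h(X)(-1)$.
By Theorem~\ref{t:smash} every morphism $\I \to h(X)(r)$ in $\sC$ factors through $L$, so
that $\Hom_{\sC}(\I,N(r)) = 0$.
Now $h^d(X)$ is a direct summand of $N \oplus h^{d-2}(X)(-1)$ in $\Mhom(k)$, and hence in
$\sC$.
Thus \eqref{e:negative} for $j = d$ follows from the case $j = d-2$.
\end{proof}

For an abelian variety, Corollary~\ref{c:negative} says that under $\FD(p,\infty)$ the
summands $\CH^r_{(s)}$ of Beauville's decomposition with $s > 0$ consist of smash nilpotent
cycles.
This is known unconditionally for $s$ odd \cite{KS09} and for $1$-cycles \cite{Seb13}.
To deduce all of Voevodsky's conjecture from finite-dimensionality, it would remain by
(F2) to treat numerically trivial morphisms $\I \to M$ with $M$ of even weight $\ge 0$.
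Our method does not reach these.

\end{document}
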